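\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A stable metric for reflexive spaces]{A stable metric for reflexive spaces with applications to coarse and uniform embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B80, 46B85, 46B10, 46B45}
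\keywords{Stable metric, reflexive space, coarse embedding, uniform embedding, Lipschitz-free space, Garling space}

\begin{abstract}
We prove that every reflexive Banach space carries a stable metric which is Lipschitz equivalent to its norm. For separable spaces the distortion can be taken arbitrarily close to $3$, and this value cannot be lowered. We also prove that the Lipschitz-free space over a snowflake of a stable metric space is a stable Banach space. Consequently, every reflexive space embeds coarsely and uniformly into a stable Banach space. This answers in the affirmative a question raised by Kalton in 2007.
\end{abstract}

\maketitle

\section{Introduction and background}\label{sec:intro}

\noindent A metric space $(M,d)$ is \emph{stable} if
\begin{equation}\label{eq:stable}
\lim_n\lim_m d(x_n,y_m)=\lim_m\lim_n d(x_n,y_m)
\end{equation}
for all bounded sequences $(x_n)$ and $(y_m)$ for which the limits exist. A Banach space is stable if the metric of its norm is. Krivine and Maurey \cite{KM} introduced the notion and proved that every infinite-dimensional stable Banach space contains some $\ell_p$, $1\le p<\infty$. In the linear theory, stability and reflexivity are independent: $L_1$ is stable, whereas Tsirelson's reflexive space \cite{Ts} has no equivalent stable norm.

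The two notions come closer once nonlinear maps are allowed. Suppose that a map $f$ between metric spaces satisfies
\[
\alpha(d(x,y))\le d(f(x),f(y))\le\beta(d(x,y))
\]
for some non-decreasing $\alpha,\beta\colon[0,\infty)\to[0,\infty]$. It is a \emph{coarse embedding} if $\beta$ is finite and $\alpha(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\beta(t)\to0$ as $t\to0$ and $\alpha(t)>0$ for $t>0$. Kalton \cite[Theorem 2.1]{K07} proved that every stable metric space admits a map into a reflexive Banach space which is an embedding in both senses. He asked about the converse \cite[Problem 6.1]{K07}.

\begin{problem}\label{prob:metric}
Does every (separable) reflexive Banach space embed coarsely, or uniformly, into a stable metric space?
\end{problem}

The question has a more demanding form, for which we refer to \cite{BS}.

\begin{problem}\label{prob:Banach}
Does every (separable) reflexive Banach space embed coarsely, or uniformly, into a stable Banach space?
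\end{problem}

Let us review what is known. Call a Banach space \emph{superstable} if all the spaces finitely representable in it are stable. Raynaud \cite{R} showed that an infinite-dimensional Banach space which embeds uniformly into a superstable space contains some $\ell_p$. Braga and Swift \cite{BS} showed that one which embeds coarsely has an $\ell_p$ spreading model for some $p<\infty$. So the answer is negative for superstable targets. It is also negative for translation invariant metrics: by Ben Yaacov, Berenstein and Ferri \cite{BBF}, Tsirelson's space has no uniformly equivalent metric which is both stable and invariant. On the other hand, the obstructions devised for general stable targets do not separate the two classes. Both have Kalton's property $\mathcal Q$ \cite{K07}, and Baudier, Schlumprecht and Zs\'ak \cite{BSZ} proved that reflexive spaces satisfy a weak form of \eqref{eq:stable} called upper stability. Baudier and Lancien \cite{BL} sharpened Kalton's embedding quantitatively. We know of no earlier solution to either problem.

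We answer both problems positively, with no separability assumption. Section~\ref{sec:metric} shows that every reflexive space is bi-Lipschitz equivalent to a stable metric space (Theorem~\ref{thm:metric}). Section~\ref{sec:free} shows that every stable metric space embeds coarsely and uniformly into a stable Banach space (Theorem~\ref{thm:free}). The consequences are collected in Section~\ref{sec:app}.

Our construction has a parallel in the work of Albiac, Ansorena, Dilworth and Kutzarova \cite{AADK} on subsymmetric sequences. They separate a sequence into a part that persists, which they call a seed, and a part that vanishes, and they record the relative order of the pieces by what they call a positioning. They then show that in a Garling space the side on which a vanishing block lies decides whether two norms combine as in $\ell_p$ or as in $\ell_\infty$. This is a failure of \eqref{eq:stable}, and it locates the cause, namely the interaction of two pieces that both escape. We build a distance in which each sequence is compared only with the persistent part of the other, so that the positioning cannot be detected. A second splitting of the same kind, this time for measures, underlies Section~\ref{sec:free}. It is the term positioning and the order effect in Garling spaces that we take from \cite{AADK}; their dichotomy theorem itself is not invoked.

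All spaces are real; a complex space is regarded as a real one. We fix a free ultrafilter $\UU$ on $\NN$, and limits in $n$ or $m$ which may not exist in the ordinary sense are taken along $\UU$. A pair of indices has two \emph{positionings}, which give the iterated limits $\lim_n\lim_m$ and $\lim_m\lim_n$. We write $\Lim$ for either of them. A statement about $\Lim$ is thus a statement about both. Each is the limit along an ultrafilter on $\NN^2$, whose members we call \emph{large}. By a diagonal argument, a metric is stable if and only if \eqref{eq:stable} holds along $\UU$ for all bounded sequences. When checking stability we may assume that the ordinary limits exist, and so we may pass to subsequences.

\section{A stable metric on a reflexive space}\label{sec:metric}

\noindent This section is devoted to the following result.

\begin{theorem}\label{thm:metric}
Every reflexive Banach space $X$ admits a stable metric $d$ such that
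\[
\tfrac18\|x-y\|\le d(x,y)\le\|x-y\|,\qquad x,y\in X.
\]
For separable spaces the constant $8$ can be replaced by any $C>3$, and in general by no $C<3$.
\end{theorem}

\subsection{Functions that do not detect the positioning}
The first lemma is a form of Grothendieck's double limit criterion.

\begin{lemma}\label{lem:indep}
Let $X$ be reflexive and let $(f_n)$ be bounded in $X^*$. Let $(Z_m)$ be non-empty compact subsets of $X$ such that $\max_{z\in Z_m}|f(z)|\to0$ for every $f\in X^*$. Then $\Lim\max_{z\in Z_m}|f_n(z)|=0$.
\end{lemma}

\begin{proof}
If the inner limit is in $m$, this is the hypothesis. Otherwise, let $f$ be the weak limit of $(f_n)$ along $\UU$. The convergence is uniform on each $Z_m$, so the inner limit is $\max_{z\in Z_m}|f(z)|$.
\end{proof}

We say that $A\colon X\times X\to[0,\infty)$ is \emph{admissible} if it has the following properties.
\begin{enumerate}
\item[(a)] $A(y,y)=0$, $A(z,y)\le\|z\|=A(z,0)$, and $|A(z,x)-A(z,y)|\le\|x-y\|$.
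\item[(b)] If $y_m\to y$ weakly, then $\limsup_m\sup_{z}\,(A(z,y_m)-A(z,y))\le0$.
\item[(c)] If $y_m\to y$ weakly and $(z_n)$ is bounded, then
\[
\Lim\,(A(z_n,y_m)-A(z_n,y))\ge0.
\]
\end{enumerate}
One may think of $A(z,y)$ as measuring the part of $z$ which is missing from $y$.

\begin{proposition}\label{prop:adm}
Let $A$ be admissible on a reflexive space $X$, and suppose that $\|x-y\|\le C\max\{A(x,y),A(y,x)\}$ for all $x,y\in X$. Then for each $0<\lambda<1$ there is a stable metric $d$ on $X$ with
\[
\frac{\lambda}{C}\|x-y\|\le d(x,y)\le\|x-y\|,\qquad x,y\in X.
\]
\end{proposition}

\begin{proof}
Put $\tilde A(z,y)=\min\{A(z,y),\lambda\|z\|\}$. This function is $1$-Lipschitz in $y$, vanishes on the diagonal, and inherits (b) and (c). By (a) we have $\tilde A\ge\lambda A$ and
\begin{equation}\label{eq:far}
\tilde A(z,y)=\lambda\|z\|\quad\text{whenever}\quad\|y\|\le(1-\lambda)\|z\|.
\end{equation}
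Define
\[
D(x,y)=\sup_z\,(\tilde A(z,y)-\tilde A(z,x)),\qquad d(x,y)=\max\{D(x,y),D(y,x)\}.
\]
Then $d$ satisfies the triangle inequality and $d(x,y)\le\|x-y\|$. The choice $z=x$ gives $D(x,y)\ge\lambda A(x,y)$, whence the lower estimate.

To check stability we may assume that $x_n\to x$ and $y_m\to y$ weakly. By (b), $\Lim D(x_n,y_m)\le\lim_nD(x_n,y)$. For the reverse inequality choose $z_n$ with
\[
\tilde A(z_n,y)-\tilde A(z_n,x_n)>D(x_n,y)-1/n.
\]
By \eqref{eq:far} every $z$ of large norm contributes $0$ to the supremum, as does $z=0$. Hence $(z_n)$ can be taken bounded. Since
\[
D(x_n,y_m)\ge D(x_n,y)-1/n+\tilde A(z_n,y_m)-\tilde A(z_n,y),
\]
property (c) yields $\Lim D(x_n,y_m)=\lim_nD(x_n,y)$. The same argument applies to $D(y_m,x_n)$. Therefore
\[
\Lim d(x_n,y_m)=\max\Big\{\lim_nD(x_n,y),\ \lim_mD(y_m,x)\Big\},
\]
and the right side does not depend on the positioning.
\end{proof}

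\subsection{The separable case}
Let $X$ be separable and reflexive, and let $(a_j)_{j\ge0}$ be dense in $X$, with $a_0=0$. Choose finite sets $\{0\}=F_0\subseteq F_1\subseteq\cdots$ in the unit ball of $X^*$ such that the seminorms $h_j(w)=\max_{f\in F_j}|f(w)|$ satisfy
\[
h_j(a_i-a_l)=\|a_i-a_l\|,\qquad i,l\le j.
\]
Comparing each point of a dense sequence with its predecessors is a device that goes back to Aharoni's embedding into $c_0$ \cite{Ah}. For $w\in X$ we have
\begin{equation}\label{eq:anchor}
h_j(a_j-w)\ge\|a_j-a_i\|-\|w-a_i\|\ge\|a_j-w\|-2\|w-a_i\|,\qquad j\ge i.
\end{equation}
We shall use two more facts. First, by \eqref{eq:anchor},
\begin{equation}\label{eq:late}
\lim_j\,(\|a_j-w\|-h_j(a_j-w))=0,\qquad w\in X.
\end{equation}
Second, the seminorms $h_j$ are weakly continuous and increase pointwise to the norm. So, along any ultrafilter,
\begin{equation}\label{eq:lsc}
\lim h_{j_k}(w_k)\ge\|w\|\quad\text{if $j_k\to\infty$ and $w_k\to w$ weakly.}
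\end{equation}

\begin{proposition}\label{prop:sep}
The function
\[
A(z,y)=\inf_j\,(\|z-a_j\|+h_j(a_j-y))
\]
is admissible, and $\|x-y\|\le3\max\{A(x,y),A(y,x)\}$.
\end{proposition}

\begin{proof}
Property (a) is clear. It implies $A(z,y)\le\|z-y\|$.

To prove (b), fix $\ee>0$ and $i$ with $\|y-a_i\|<\ee$. For $j\ge i$, \eqref{eq:anchor} gives
\[
\|z-a_j\|+h_j(a_j-y)\ge\|z-a_i\|-\ee\ge\|z-a_i\|+h_i(a_i-y)-2\ee.
\]
So the indices $j\le i$ compute $A(z,y)$ up to $2\ee$, whatever $z$ is. Hence $A(z,y_m)\le A(z,y)+2\ee+h_i(y_m-y)$, and $h_i(y_m-y)\to0$.

To prove (c), fix $\ee>0$ and choose $j=j(n,m)$ with
\[
\|z_n-a_j\|+h_j(a_j-y_m)\le A(z_n,y_m)+\ee.
\]
The vectors $a_{j(n,m)}$ form a bounded set. It suffices to show that the left side has limit at least $\lim_nA(z_n,y)$. This is clear if $j$ is constant on a large set, so assume that $\Lim j=\infty$. Take $f_n$ in the unit ball of $X^*$ with $f_n(z_n-y)=\|z_n-y\|$. Since $\|z_n-a_j\|\ge A(z_n,y)-f_n(a_j-y)$, we need only prove that
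\begin{equation}\label{eq:goal}
\Lim\,(h_j(a_j-y_m)-f_n(a_j-y))\ge0.
\end{equation}
Now either $j$ tends to infinity already in the inner limit, or $j$ agrees on a large set with a function of the outer index which tends to infinity. This gives two cases for each positioning.

Suppose that the inner limit is in $m$. In the first case, fix $n$ and let $a$ be the weak limit of $a_j$. By \eqref{eq:lsc} the inner limit is at least $\|a-y\|-f_n(a-y)\ge0$. In the second case it is at least $h_j(a_j-y)-\|a_j-y\|$, which tends to $0$ by \eqref{eq:late}.

Suppose that the inner limit is in $n$, and let $f$ be the weak limit of $(f_n)$. In the first case, by \eqref{eq:late}, the inner limit equals
\[
\lim_n\,(\|a_j-y_m\|-f_n(a_j-y))\ge-f(y_m-y),
\]
and $f(y_m-y)\to0$. In the second case let $a$ be the weak limit of $a_{j(m)}$. By \eqref{eq:lsc} the iterated limit is at least $\|a-y\|-f(a-y)\ge0$. This proves \eqref{eq:goal}.

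Finally, let $t>\max\{A(x,y),A(y,x)\}$. There are $j$ and $i$ such that
\[
\|x-a_j\|+h_j(a_j-y)<t,\qquad\|y-a_i\|+h_i(a_i-x)<t.
\]
By symmetry we may assume that $j\ge i$. Then, by \eqref{eq:anchor},
\[
\|x-y\|\le\|x-a_j\|+h_j(a_j-y)+2\|y-a_i\|<3t.\qedhere
\]
\end{proof}

\subsection{The general case}
An enumeration of type $\NN$ is no longer available, and we replace it with the lattice of supports. A biorthogonal system $(e_\gamma,e_\gamma^*)_{\gamma\in\Gamma}$ in $X$ is a \emph{strong Markushevich basis} if every $x\in X$ lies in the closed linear span of $\{e_\gamma\colon\gamma\in\supp(x)\}$, where $\supp(x)=\{\gamma\colon e^*_\gamma(x)\ne0\}$. Every reflexive space has one. This follows from Terenzi's theorem for separable spaces \cite{Te} by means of projectional resolutions of the identity; see \cite[Section 5.1]{HMVZ}.

Fix such a basis in a reflexive space $X$. For $B\subseteq\Gamma$ put
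\[
E_B=\{x\in X\colon\supp(x)\subseteq B\},\qquad\partial_B(x)=\dist(x,E_B).
\]
The finitely supported vectors of $E_B$ are dense in $E_B$. In particular, all supports are countable.

\begin{lemma}\label{lem:supports}
Let $y_m\to y$ weakly in $X$.
\begin{enumerate}
\item[(i)] For each $\ee>0$ there is a finite $G\subseteq\Gamma$ such that $\partial_{C\cap G}(y)\le\partial_C(y)+\ee$ for all $C\subseteq\Gamma$.
\item[(ii)] $\limsup_m\sup_{C\subseteq\Gamma}\,(\partial_C(y)-\partial_C(y_m))\le0$.
\item[(iii)] There are finite sets $V_m\subseteq\Gamma$ with $\partial_{V_m}(y_m-y)\to0$ such that
\[
\Lim\,(\partial_S(z_n)-\partial_{S\cup V_m}(z_n))=0
\]
for every finite $S\subseteq\Gamma$ and every bounded sequence $(z_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that, along some ultrafilter, the indicators of sets $C_k$ converge pointwise to that of $C$ and a bounded family $(w_k)$ converges weakly to $y$. Then
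\begin{equation}\label{eq:mosco}
\lim\partial_{C_k}(w_k)\ge\partial_C(y)=\lim\partial_{C_k}(y).
\end{equation}
Indeed, nearest points to $w_k$ in $E_{C_k}$ are bounded, and their weak limit is supported in $C$. This gives the inequality, also when $w_k=y$. Conversely, a finitely supported vector of $E_C$ belongs to $E_{C_k}$ for almost all $k$, and the equality follows.

Thus $C\mapsto\partial_C(y)$ is continuous, hence uniformly continuous, on the compact space $\{0,1\}^\Gamma$. This proves (i). If (ii) failed, we could choose offending sets $C_m$ for infinitely many $m$, and an ultrafilter containing these $m$ would contradict \eqref{eq:mosco}.

To prove (iii), put $v_m=y_m-y$ and let $\gamma_1,\gamma_2,\dots$ list the union of the supports of these vectors. Choose $k_m\to\infty$ so slowly that
\[
\sum_{k\le k_m}e^*_{\gamma_k}(v_m)e_{\gamma_k}\to0.
\]
Subtract this sum from $v_m$ and approximate the remainder within $1/m$ by a vector with finite support $V_m\subseteq\{\gamma_k\colon k>k_m\}$. Then $\partial_{V_m}(v_m)\to0$, and each $\gamma$ belongs to finitely many $V_m$.

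Given $S$ and $(z_n)$, take $f_n$ in the unit ball of $X^*$ which vanishes on $E_S$ and satisfies $f_n(z_n)=\partial_S(z_n)$. Let $e$ be a nearest point to $z_n$ in $E_{S\cup V_m}$, so that $\|e\|\le2\|z_n\|$. Deleting from $e$ its coordinates in $S$, we obtain a vector of
\[
Z_m=\{v\in E_{V_m}\colon\|v\|\le c\},
\]
where $c$ depends only on $S$ and $\sup_n\|z_n\|$. Applying $f_n$ to $z_n-e$ gives
\[
0\le\partial_S(z_n)-\partial_{S\cup V_m}(z_n)\le\max_{v\in Z_m}|f_n(v)|.
\]
The sets $Z_m$ are compact. Every weak cluster point of a sequence with $m$th term in $Z_m$ has empty support, and so is $0$. Hence Lemma~\ref{lem:indep} applies.
\end{proof}

Fix $0<\lambda<1$. For each finite $S\subseteq\Gamma$ choose a finite subset $F_S$ of the unit ball of $X^*$ with $\max_{f\in F_S}|f(w)|\ge\lambda\|w\|$ for $w\in E_S$, and take $F_\emptyset=\{0\}$. For finite $B\subseteq\Gamma$ define
\begin{align*}
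h_B(w)&=\max\{|f(w)|\colon f\in F_S,\ S\subseteq B\},\\
\Delta_B(z,y)&=\sup_{C\subseteq\Gamma}\,(\partial_{B\cap C}(z)-\partial_C(y)).
\end{align*}
The seminorms $h_B$ are weakly continuous and increase with $B$. The role of the intersection $B\cap C$ is that nothing is gained by adding to $B$ coordinates which $y$ does not use.

\begin{proposition}\label{prop:general}
The function
\[
A(z,y)=\inf_{B\text{ finite}}\max\{h_B(z-y),\Delta_B(z,y)\}
\]
is admissible, and $\|x-y\|\le(3+4/\lambda)\max\{A(x,y),A(y,x)\}$.
\end{proposition}

\begin{proof}
Clearly $A$ is $1$-Lipschitz in $y$. Taking $B=\emptyset$ gives $A(z,y)\le\|z\|$, and taking $C=\emptyset$ gives $A(z,0)\ge\|z\|$. Fix $y$ and $\ee>0$, and let $G$ be as in Lemma~\ref{lem:supports}(i). Then $\Delta_G(y,y)\le\ee$. Hence $A(y,y)=0$, and (a) holds.

We next reduce the computation of $A(\cdot,y)$ to subsets of $G$. Put
\begin{align*}
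\Delta^G_B(z)&=\max_{C\subseteq G}\,(\partial_{B\cap C}(z)-\partial_C(y)),\\
A^G(z)&=\min_{S\subseteq G}\max\{h_S(z-y),\Delta_S^G(z)\}.
\end{align*}
Replacing $C$ by $C\cap G$ shows that $\Delta_B^G(z)\le\Delta_B(z,y)\le\Delta_B^G(z)+\ee$. Moreover $\Delta^G_B=\Delta^G_{B\cap G}$ and $h_{B\cap G}\le h_B$. Therefore
\begin{equation}\label{eq:reduce}
A^G(z)\le A(z,y)\le A^G(z)+\ee,\qquad z\in X.
\end{equation}

Let $y_m\to y$ weakly. Using only sets $B\subseteq G$, we obtain for every $z$
\[
A(z,y_m)\le A^G(z)+\ee+h_G(y_m-y)+\sup_C\,(\partial_C(y)-\partial_C(y_m)).
\]
Here the last supremum is non-negative, as $C=\Gamma$ shows. So (b) follows from \eqref{eq:reduce} and Lemma~\ref{lem:supports}(ii).

Let $(z_n)$ be bounded, take $(V_m)$ from Lemma~\ref{lem:supports}(iii), and put
\[
\eta_{n,m}=h_G(y_m-y)+\partial_{V_m}(y_m-y)+\max_{S\subseteq G}\,(\partial_S(z_n)-\partial_{S\cup V_m}(z_n)).
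\]
Then $\Lim\eta_{n,m}=0$. Given a finite set $B$, put $S=B\cap G$. We have $h_B(z_n-y_m)\ge h_S(z_n-y)-\eta_{n,m}$. If $C\subseteq G$, then $B\cap(C\cup V_m)\subseteq(S\cap C)\cup V_m$. Testing $\Delta_B$ with the set $C\cup V_m$ therefore gives
\begin{align*}
\Delta_B(z_n,y_m)&\ge\partial_{(S\cap C)\cup V_m}(z_n)-\partial_C(y)-\partial_{V_m}(y_m-y)\\
&\ge\partial_{S\cap C}(z_n)-\partial_C(y)-\eta_{n,m}.
\end{align*}
It follows that $A(z_n,y_m)\ge A^G(z_n)-\eta_{n,m}$. By \eqref{eq:reduce}, (c) holds.

Finally, let $t>\max\{A(x,y),A(y,x)\}$. Choose finite sets $B$ and $B'$ such that $h_B(x-y)$, $\Delta_B(x,y)$ and $\Delta_{B'}(y,x)$ are less than $t$. Testing $\Delta_B(x,y)$ with $C=\Gamma$ gives $\partial_B(x)<t$. Testing $\Delta_{B'}(y,x)$ with $C=B$ gives
\[
\partial_B(y)\le\partial_{B'\cap B}(y)<t+\partial_B(x)<2t.
\]
So there is $b\in E_B$ with $\|x-y-b\|<3t$. Then $\lambda\|b\|\le h_B(b)<4t$, and $\|x-y\|<(3+4/\lambda)t$.
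\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
The positive assertions follow from Proposition~\ref{prop:adm}, combined with Proposition~\ref{prop:general} or Proposition~\ref{prop:sep}, for $\lambda$ close to $1$.

To see that $3$ cannot be lowered, take a Hilbert space with orthonormal basis $\{a\}\cup\{u_n\}_{n\ge1}\cup\{v_m\}_{m\ge1}$ and norm $|\cdot|$. Give it the equivalent norm
\[
\|x\|=\max\Big\{\tfrac14|x|,\ \sup_{n<m}|\langle x,a+u_n+v_m\rangle|\Big\}.
\]
Put $x_n=a-2u_n$ and $y_m=2v_m$. Then $\|x_n-y_m\|$ equals $3$ if $n<m$ and $1$ otherwise. If $d$ is stable and $C^{-1}\|x-y\|\le d(x,y)\le\|x-y\|$, then \eqref{eq:stable} forces $3/C\le1$.
\end{proof}

\section{Stable Lipschitz-free spaces}\label{sec:free}

\noindent By a \emph{gauge} we mean a continuous, concave, increasing and unbounded function $\omega\colon[0,\infty)\to[0,\infty)$ such that $\omega(0)=0$ and $\omega(t)/t\to\infty$ as $t\to0$. The snowflake functions $t^\theta$, $0<\theta<1$, are examples.

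Throughout this section $(M,d)$ is a stable metric space with a base point $0$, $\omega$ is a gauge, and $\rho=\omega\circ d$. Then $\rho$ is again a stable metric. Balls and Lipschitz constants refer to $\rho$, and $U(R)$ is the closed ball of radius $R$ about $0$. Let $\LL$ be the set of $1$-Lipschitz real functions on $M$ which vanish at $0$. For a finitely supported signed measure $\mu$ on $M\setminus\{0\}$ put
\[
\langle\varphi,\mu\rangle=\int\varphi\,d\mu,\qquad\|\mu\|=\sup_{\varphi\in\LL}\langle\varphi,\mu\rangle.
\]
The completion under this norm is the \emph{Lipschitz-free space} $\FF_\omega(M)$. The unit ball of its dual is $\LL$, and the Dirac measures, with $\delta_0=0$, form an isometric copy of $(M,\rho)$; see \cite{GK,K04}.

\begin{theorem}\label{thm:free}
If $M$ is a stable metric space and $\omega$ is a gauge, then $\FF_\omega(M)$ is a stable Banach space.
\end{theorem}

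Let $\MM(R)$ be the set of finitely supported measures which are carried by $U(R)$ and have total variation at most $R$. It is convex and symmetric, and $\MM(R)+\MM(R')\subseteq\MM(R+R')$. We shall split a bounded sequence into a part that stays in some $\MM(R)$ and a part that escapes from all these sets, and treat the two parts separately.

\subsection{The persistent part}

\begin{proposition}\label{prop:tight}
If $(\mu_n)$ and $(\nu_m)$ lie in $\MM(R)$, then
\[
\lim_n\lim_m\|\mu_n+\nu_m\|=\lim_m\lim_n\|\mu_n+\nu_m\|.
\]
\end{proposition}

\begin{proof}
We may assume that the ordinary limits exist. Fix $\ee>0$.

\emph{Step 1: types.} We use the space of types of \cite{KM}. Let $M_0$ be the countable set consisting of $0$ and the supports of all the measures. Identify $x\in M_0$ with $\rho(x,\cdot)\in[0,2R]^{M_0}$, and let $\TT$ be the closure of $M_0$ in the product topology. It is compact and metrizable. If $x_n\to s$ and $y_m\to t$ in $\TT$, then stability shows that every cluster value of $(t(x_n))$ equals every cluster value of $(s(y_m))$. Their common value $\bar\rho(s,t)$ therefore depends only on $s$ and $t$. For fixed $t$, the function $\bar\rho(\cdot,t)$ extends $t$ from the dense set $M_0$ by taking limits, so it is continuous. Thus $\bar\rho$ is a symmetric, separately continuous extension of $\rho$.

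Give $\TT$ the auxiliary metric $\sup_t|\bar\rho(s,t)-\bar\rho(s',t)|$. This metric is separable, because $C(\TT)$ is, and its closed balls are closed in $\TT$. Passing to a subsequence, we may assume that $(|\mu_n|)$ converges weak$^*$ to a measure on $\TT$. By inner regularity there are finitely many disjoint compact sets $K_i\subseteq\TT$, each of auxiliary diameter at most $\ee$, whose union misses less than $\ee$ of this measure.

For each open neighborhood of $\bigcup_iK_i$, the $|\mu_n|$-measure of its complement is eventually less than $\ee$. Let the neighborhoods shrink slowly with $n$. We obtain, for all large $n$, a restriction $\tilde\mu_n$ of $\mu_n$ with $\|\mu_n-\tilde\mu_n\|\le\ee R$, whose support is the union of sets $P_{n,i}$ such that every sequence with $n$th term in $P_{n,i}$ clusters only in $K_i$. Passing to a subsequence and discarding some $i$, we may assume that no $P_{n,i}$ is empty. In the same way we obtain measures $\tilde\nu_m$, sets $Q_{m,j}$ and compact sets $K_j'$.

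Pick $s_i\in K_i$ and $t_j\in K_j'$, and put $r_{ij}=\bar\rho(s_i,t_j)$. We claim that
\begin{equation}\label{eq:cross}
\Lim\max\{|\rho(x,y)-r_{ij}|\colon x\in P_{n,i},\ y\in Q_{m,j}\}\le2\ee.
\end{equation}
Indeed, suppose that the inner limit is in $n$. For fixed $y$ we have
\[
\limsup_n\max_{x\in P_{n,i}}|\rho(x,y)-\bar\rho(s_i,y)|\le\ee.
\]
Likewise $\limsup_m\max_{y\in Q_{m,j}}|\bar\rho(s_i,y)-r_{ij}|\le\ee$. The other positioning is symmetric.

\emph{Step 2: changing the positioning.} The \emph{profile} of $\varphi\in\LL$ at $n$ is the list formed by $\langle\varphi,\tilde\mu_n\rangle$ and the maximum and the minimum of $\varphi$ on each $P_{n,i}$. Profiles lie in a fixed bounded subset of a finite-dimensional space. So, after passing to a subsequence, every profile at $n$ is coordinatewise within $\ee$ of some profile at $n'$, for all $n$ and $n'$. We arrange the same for the profiles at $m$, defined through $\tilde\nu_m$ and $Q_{m,j}$.

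Choose a pair $(n,m)$ at which $\|\mu_n+\nu_m\|$ is within $\ee$ of one of the iterated limits, and a pair $(n',m')$ at which the norm is within $\ee$ of the other. By \eqref{eq:cross} we can ensure that, at both pairs, all the maxima appearing there are at most $3\ee$.

Let $\varphi\in\LL$. Take $\varphi_1\in\LL$ whose profile at $n'$ is within $\ee$ of that of $\varphi$ at $n$. Take $\varphi_2\in\LL$ whose profile at $m'$ is within $\ee$ of that of $\varphi$ at $m$. For $x\in P_{n',i}$ and $y\in Q_{m',j}$,
\[
\varphi_1(x)-\varphi_2(y)\le\max_{P_{n,i}}\varphi-\min_{Q_{m,j}}\varphi+2\ee\le r_{ij}+5\ee\le\rho(x,y)+8\ee,
\]
and similarly for $\varphi_2(y)-\varphi_1(x)$. Let $\chi$ be the minimum of the functions $\rho(0,\cdot)$,
\[
\varphi_1(x)+\rho(x,\cdot)\quad(x\in\supp\tilde\mu_{n'}),\qquad\varphi_2(y)+\rho(y,\cdot)\quad(y\in\supp\tilde\nu_{m'}).
\]
Then $\chi\in\LL$. It is within $8\ee$ of $\varphi_1$ on $\supp\tilde\mu_{n'}$ and within $8\ee$ of $\varphi_2$ on $\supp\tilde\nu_{m'}$. Hence
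\[
\|\tilde\mu_{n'}+\tilde\nu_{m'}\|\ge\langle\chi,\tilde\mu_{n'}+\tilde\nu_{m'}\rangle\ge\langle\varphi,\tilde\mu_n+\tilde\nu_m\rangle-2\ee-16\ee R.
\]
Take the supremum over $\varphi$, and then interchange the two pairs. We conclude that the iterated limits differ by at most $(4+20R)\ee$.
\end{proof}

\subsection{The escaping part}
The gauge enters here, through the fact that norming functions can be flattened at small scales. This idea underlies Kalton's proof that $\FF_\omega(M)$ has the Schur property \cite{K04}.

\begin{lemma}\label{lem:flat}
Given $R,\tau>0$ there are $\eta,R_1>0$ with the following property. For each $\kappa\in\MM(R)$ there is $\psi\in\LL$ with $\langle\psi,\kappa\rangle\ge\|\kappa\|-\tau$ such that $\varphi\pm\psi$ is $(1+\tau)$-Lipschitz whenever $\varphi\in\LL$ and $|\varphi|\le\eta$ on $U(R_1)$.
\end{lemma}

\begin{proof}
Choose $L$ so large that $\zeta:=\sup_t(\omega(t)-Lt)\le\tau/(2R)$. Then $\rho'=\min\{\rho,Ld\}$ is a metric and $\rho-\zeta\le\rho'\le\rho$. Choose $r>0$ such that $Lt\le\tau\omega(t)$ whenever $\omega(t)\le r$. Put $\eta=\tau r/2$ and $R_1=2R+R/\tau$.

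Take a function in $\LL$ which norms $\kappa$, and truncate it from above and below by $\pm(2R-\rho(\cdot,0))_+$. The result $\psi_0\in\LL$ still norms $\kappa$, vanishes off $U(2R)$, and satisfies $|\psi_0|\le R$. Define
\[
\psi_1(x)=\inf_z\,(\psi_0(z)+\rho'(x,z)),\qquad\psi=\operatorname{sign}(\psi_1)\,(|\psi_1|-\zeta)_+.
\]
Since $\psi_0-\zeta\le\psi_1\le\psi_0$, we have $|\psi|\le|\psi_0|$ and $|\psi-\psi_0|\le2\zeta$. Also $\psi$ is $1$-Lipschitz for $\rho'$. Hence $\psi\in\LL$ and $\langle\psi,\kappa\rangle\ge\|\kappa\|-\tau$.

Let $x,y\in M$. If $\rho(x,y)\le r$, then $|\psi(x)-\psi(y)|\le\tau\rho(x,y)$. The same holds if one of the points is outside $U(R_1)$: either $\psi$ vanishes at both, or the other point is in $U(2R)$ and $\rho(x,y)\ge R/\tau$. In the remaining case, $|\varphi(x)-\varphi(y)|\le2\eta\le\tau\rho(x,y)$.
\end{proof}

\begin{proposition}\label{prop:escape}
Let $(\sigma_n)$ be bounded in $\FF_\omega(M)$. Suppose that $\lim_n\|\sigma_n\|\le a+\ee$ and that $\lim_n\dist(\sigma_n,\MM(R'))\ge a$ for every $R'$. Then, for every $R$,
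\[
\lim_n\inf_{\kappa\in\MM(R)}(\|\kappa+\sigma_n\|-\|\kappa\|)\ge a-\ee.
\]
\end{proposition}

\begin{proof}
Fix $\tau>0$ and take $\eta$ and $R_1$ from Lemma~\ref{lem:flat}. We may assume that $\eta\le\tau/R$. Choose $R'\ge\max\{R,R_1\}$ with $\sup_n\|\sigma_n\|\le\eta R'$. By the Hahn--Banach theorem there are $\varphi_n\in\LL$ such that
\[
\langle\varphi_n,\sigma_n\rangle=\dist(\sigma_n,\MM(R'))+\sup_{\kappa\in\MM(R')}\langle\varphi_n,\kappa\rangle.
\]
Testing the supremum with $\pm R'\delta_x$ shows that $|\varphi_n|\le\eta$ on $U(R')$.

Let $\kappa\in\MM(R)$, and let $\psi$ be as in Lemma~\ref{lem:flat}. The function $\varphi_n-\psi$ gives
\[
\langle\psi,\sigma_n\rangle\ge\langle\varphi_n,\sigma_n\rangle-(1+\tau)\|\sigma_n\|.
\]
Using now $\varphi_n+\psi$, and $|\langle\varphi_n,\kappa\rangle|\le\tau$, we obtain
\[
(1+\tau)\|\kappa+\sigma_n\|\ge\|\kappa\|-2\tau+2\dist(\sigma_n,\MM(R'))-(1+\tau)\|\sigma_n\|.
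\]
Since $\|\kappa\|\le R^2$, it remains to take the limit in $n$ and let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Let $(\mu_n)$ and $(\nu_m)$ be bounded. By density we may assume that they are finitely supported. Put
\[
a=\inf_R\lim_n\dist(\mu_n,\MM(R)),\qquad b=\inf_R\lim_m\dist(\nu_m,\MM(R)).
\]
Given $\ee>0$, for large $R$ we can write $\mu_n=\mu_n'+\mu_n''$ and $\nu_m=\nu_m'+\nu_m''$, where $\mu_n',\nu_m'\in\MM(R)$ and
\[
\lim_n\|\mu_n''\|\le a+\ee,\qquad\lim_m\|\nu_m''\|\le b+\ee.
\]
Since $\dist(\mu_n'',\MM(R'))\ge\dist(\mu_n,\MM(R+R'))$, Proposition~\ref{prop:escape} applies to $(\mu_n'')$. It applies likewise to $(\nu_m'')$, with $b$ in place of $a$. By Proposition~\ref{prop:tight}, $c=\Lim\|\mu_n'+\nu_m'\|$ does not depend on the positioning. Clearly
\[
\Lim\|\mu_n+\nu_m\|\le a+b+c+2\ee.
\]

For fixed $n$, all the measures $\mu_n+\nu_m'$ lie in a single set $\MM(R_n)$. Hence
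\[
\lim_m\|\mu_n+\nu_m\|\ge\lim_m\|\mu_n+\nu_m'\|+b-\ee.
\]
As $\mu_n'+\nu_m'\in\MM(2R)$, a second application of Proposition~\ref{prop:escape} gives
\[
\lim_n\lim_m\|\mu_n+\nu_m\|\ge a+b+c-2\ee.
\]
By symmetry the other iterated limit obeys the same bound. So the two differ by at most $4\ee$.
\end{proof}

\section{Applications to embeddings and to Garling spaces}\label{sec:app}

\noindent We can now settle Problems~\ref{prob:metric} and~\ref{prob:Banach}.

\begin{theorem}\label{thm:main}
Let $X$ be a reflexive Banach space and let $\omega$ be a gauge. There are a stable Banach space $Z$ and a map $f\colon X\to Z$ such that
\[
\tfrac18\,\omega(\|x-y\|)\le\|f(x)-f(y)\|\le\omega(\|x-y\|),\qquad x,y\in X.
\]
In particular, $f$ is both a coarse and a uniform embedding. If $X$ is separable, then so is $Z$.
\end{theorem}

\begin{proof}
Let $d$ be the metric of Theorem~\ref{thm:metric}. Put $Z=\FF_\omega(X,d)$ and $f(x)=\delta_x$. The space $Z$ is stable by Theorem~\ref{thm:free}, and $\omega(t/8)\ge\omega(t)/8$ by concavity.
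\end{proof}

For $\omega(t)=t+\min\{\sqrt t,1\}$ the embedding is in addition bi-Lipschitz for distances greater than $1$. Together with Kalton's theorem quoted in the introduction, our results identify three classes of targets.

\begin{corollary}
For a metric space $M$ the following are equivalent.
\begin{enumerate}
\item[(a)] $M$ embeds coarsely into a reflexive Banach space.
\item[(b)] $M$ embeds coarsely into a stable metric space.
\item[(c)] $M$ embeds coarsely into a stable Banach space.
\end{enumerate}
The same holds for uniform embeddings.
\end{corollary}

Tsirelson's original space is reflexive, contains no $\ell_p$, and has no $\ell_p$ spreading model for $p<\infty$. Thus Theorem~\ref{thm:main} also shows that superstability cannot be weakened to stability in the theorems of Raynaud and of Braga and Swift.

\begin{corollary}
There is a separable stable Banach space into which Tsirelson's original space embeds coarsely and uniformly.
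\end{corollary}

\begin{remark}
Theorem~\ref{thm:free} fails for $\omega(t)=t$. Let $X$ be Tsirelson's space and let $d$ be given by Theorem~\ref{thm:metric}. The free space over $(X,d)$ is isomorphic to the free space over $X$, which contains a linear copy of $X$ by Godefroy and Kalton \cite{GK}. By \cite{KM} it is not stable.
\end{remark}

We return to Garling spaces. Let $w\in c_0\setminus\ell_1$ be a positive non-increasing weight with $w_1=1$, and let $1<p<\infty$. The Garling space $g(w,p)$ is normed by
\[
\|x\|^p=\sup_{i_1<i_2<\cdots}\sum_kw_k|x_{i_k}|^p.
\]
It is separable and reflexive \cite{AAW}, and its unit vector basis $(e_n)$ is subsymmetric but not symmetric (see \cite[Section 3.3]{AADK}).

\begin{corollary}
The space $g(w,p)$ has no equivalent stable norm, but it has a Lipschitz equivalent stable metric. The infimum of the distortions of such metrics lies between $2^{1/p}$ and $3$.
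\end{corollary}

\begin{proof}
Spreading models of a stable space are symmetric \cite{KM}. Since $(e_n)$ is equivalent to its spreading models in any equivalent norm, no such norm is stable. The existence of the metric and the upper bound come from Theorem~\ref{thm:metric}.

The lower bound is the order effect found in \cite[Section 3.3]{AADK}. Put $W_k=w_1+\dots+w_k$ and $y_m=W_m^{-1/p}(e_{m+1}+\dots+e_{2m})$. Then
\begin{align*}
1+\frac{W_{m+1}-1}{W_m}\le\|e_n-y_m\|^p&\le2&&\text{if }n\le m,\\
\|e_n-y_m\|^p&=\max_{0\le k\le m}\Big(\frac{W_k}{W_m}+w_{k+1}\Big)&&\text{if }n>2m.
\end{align*}
Hence $\lim_n\lim_m\|e_n-y_m\|=2^{1/p}$ and $\lim_m\lim_n\|e_n-y_m\|=1$. We conclude as in the proof of Theorem~\ref{thm:metric}.
\end{proof}

Two questions are left open by our methods. The first is whether $3$ is the optimal constant in Theorem~\ref{thm:metric} for nonseparable spaces as well. The second arises because the space $Z$ of Theorem~\ref{thm:main} has the Schur property, and so is far from reflexive.

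\begin{problem}
Does every reflexive Banach space embed coarsely, or uniformly, into a Banach space which is both stable and reflexive?
\end{problem}

\end{document}
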